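# The eddy-diffusivity law for planar random flows and the failure of the Bouchaud–Georges exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a tracer in a steady, incompressible, planar Gaussian flow whose stream function has Hurst exponent $\gamma\in(0,1)$. Renormalization arguments predict an eddy diffusivity $L^\gamma$ at scale $L$ and a mean square displacement $t^{2/(2-\gamma)}$. Results of this kind were known only for small $\gamma$. We prove the first law, up to subpolynomial factors, for every $\gamma\in(0,1)$ and every molecular diffusivity, including zero. We prove that the second law is false for $\gamma>2/3$: the quenched exponent is strictly smaller than predicted, and the annealed exponent is strictly larger. In that range the predicted scaling holds for exactly one annealed moment, of order $2-\gamma$.

## 1. Introduction

### 1.1 The problem

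When an incompressible random flow decorrelates fast enough, a tracer diffuses at large scales. See [KLO] for stationary flows, and Komorowski and Chojecki [KC] for locally stationary Gaussian flows with finitely many modes. A basic question in turbulent transport is what replaces this picture when the flow has a power-law spectrum, so that no separation of scales is available.

Fix $\gamma\in(0,1)$. Let $\psi$ be the centered Gaussian field on $\mathbb R^2$ with $\psi(0)=0$ and

$$\mathbb E(\psi(x)-\psi(y))^2=\int|e^{ik\cdot x}-e^{ik\cdot y}|^2\,\frac{a(k)\,dk}{|k|^{2+2\gamma}}.$$

The ultraviolet cutoff $a\ge0$ is even, bounded, bounded below by a positive constant near $0$, and decays faster than any power. We assume neither isotropy nor weak disorder. The velocity $V=(-\partial_2\psi,\partial_1\psi)$ is smooth, stationary and divergence free. For $\kappa\ge0$, the tracer solves

$$dX_t=V(X_t)\,dt+\sqrt{2\kappa}\,dW_t,\qquad X_0=0.\tag{1.1}$$

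We write $\mathbb P,\mathbb E$ for the joint (annealed) law of $\psi$ and $W$, and $E^\psi$ for expectation over $W$ alone (quenched). Put $X_t^*=\sup_{s\le t}|X_s|$.

Eddies of size $L$ have speed $L^{\gamma-1}$. This suggests that a displacement $L$ takes time $L^{2-\gamma}$, and hence that

$$\text{mean square displacement}\ \approx\ t^{2/(2-\gamma)}.\tag{1.2}$$

This exponent was proposed as exact by Honkonen and Karjalainen [HK] and by Bouchaud and Georges [BG, §4.3.2.2]. It is also the exponent of the frozen-flow regime in Fannjiang's phase diagram [F].

### 1.2 Previous results

- Komorowski and Olla [KO] proved annealed superdiffusivity, with upper and lower bounds on the exponent that do not match.
- At the borderline $\gamma=0$, the law $t\sqrt{\log t}$ was established through the works [TV, CHT, CMOW, ABK1].
- The best result for $\gamma>0$ is due to Armstrong, Bou-Rabee and Kuusi [ABK2]. They prove (1.2), quenched and annealed, in every dimension, **for sufficiently small $\gamma$**. They treat self-similar fields, not necessarily Gaussian, without an ultraviolet cutoff. They point out that the prediction for larger $\gamma$ is an extrapolation.

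To my knowledge, no exact exponent was known for this model outside the perturbative range, and (1.2) was open there.

### 1.3 New results

Let $N_L(t)$ be the largest number of non-overlapping intervals $[s,s']\subset[0,t]$ with $|X_{s'}-X_s|\ge L$. The increments of $X$ are stationary under $\mathbb P$, so $\mathbb EN_L(t)$ is superadditive in $t$. Define

$$\lambda(L)=\lim_{t\to\infty}\frac{\mathbb EN_L(t)}t=\sup_{t>0}\frac{\mathbb EN_L(t)}t,\qquad \zeta(p)=\limsup_{t\to\infty}\frac{\log\mathbb E|X_t|^p}{\log t}.$$

Thus $\lambda(L)$ is the long-run rate of displacements of size $L$. The quantity $L^2\lambda(L)$ is the eddy diffusivity at scale $L$, in the spirit of the fixed-scale statistics of [ABCCV].

**Theorem A (eddy-diffusivity law).** *For every $\gamma\in(0,1)$ and $\kappa\ge0$,*

$$L^2\lambda(L)=L^{\gamma+o(1)}\qquad(L\to\infty).$$

*Moreover:*

1. *$\mathbb P(X_t^*\ge L)\le C_\varepsilon\,t\,L^{\gamma-2+\varepsilon}$ for all $\varepsilon,t>0$ and $L\ge1$, uniformly in $\kappa\in[0,1]$.*
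2. *Almost surely, $X_t^*\le t^{1/(2-\gamma)+o(1)}$.*
3. *$\zeta(2-\gamma)=1$.*

**Theorem B (failure of the predicted exponent).** *Let $2/3<\gamma<1$ and $\kappa\ge0$.*

1. *Almost surely, $E^\psi(X_t^*)^p\le t^{p/(2\gamma)+o(1)}$ for every $p>0$. In particular, the quenched mean square displacement has exponent at most $1/\gamma<2/(2-\gamma)$.*
2. *We have $\zeta(p)<p/(2-\gamma)$ for $0<p<2-\gamma$, and $\zeta(p)>p/(2-\gamma)$ for $p>2-\gamma$. In particular, $\zeta(2)>2/(2-\gamma)$.*

*If $\kappa=0$, part 2 holds for every $\gamma\in(0,1)$.*

So (1.2) fails in both its quenched and its annealed form, in opposite directions. As $\gamma\uparrow1$, the prediction approaches ballistic motion, whereas the quenched bound approaches ordinary diffusion. Part 2 is strong anomalous diffusion in the sense of [CMMV].

One inequality holds in every dimension.

**Theorem C.** *Let $V$ be a smooth, stationary, centered, divergence-free Gaussian field on $\mathbb R^d$, $d\ge2$. Suppose that, for some $\gamma\in(0,1)$, the trace of its spectral measure gives mass at least $cL^{2\gamma-2}$ to $\{|k|\le1/L\}$ for all large $L$. Then, for every $\kappa\ge0$, the solution of (1.1) satisfies*

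$$\sum_{j\ge0}2^{-j}\,\mathbb E|X_{2^j}|^{2-\gamma}=\infty.$$

*In particular, $\zeta(p)\ge p/(2-\gamma)$ for all $p\ge2-\gamma$.*

We do not determine the quenched exponent outside the perturbative range, and we do not claim that $2/3$ is the exact threshold. For small $\gamma$, the estimates of [ABK2] are more precise than ours.

### 1.4 Method

The main difficulty is the upper bound on $\lambda(L)$. It reduces to showing that an annulus of size $L$ has capacity at most $L^{\gamma+o(1)}$. For a reversible diffusion, capacities obey a series law. Here that law can fail, because thin streams may carry particles a long way in opposite directions, as in a shear flow.

We show that the part of the current which violates the series law must follow approximate level lines of $\psi$ (§§4–5). We also show that all long approximate level lines pass through few small discs, which we call gates (§3). Following the current through nested gates improves any capacity exponent larger than $\gamma$.

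The importance of level lines in such flows was stressed heuristically by Isichenko and Kalda [IK]; see also [KH]. Lemma 4 uses the Radó–Kneser–Choquet univalence argument, in the spirit of [AN]. The lower bound uses the dyadic decomposition behind Young's integral. Lemma 7 uses Davies' exponential weights [D]. The value $2/3$ is the Obukhov–Corrsin threshold for the scalar $\psi$ itself. Related obstructions to anomalous dissipation, for more regular fields, appear in [BBDM].

## 2. Preliminaries

A time change reduces us to $\kappa\in[0,1]$. Constants may depend on $\gamma$, $a$ and fixed auxiliary exponents, but not on $\kappa$. An event holds *with overwhelming probability in $r$* if it fails with probability at most $C_qr^{-q}$ for every $q$, uniformly in the other scales involved.

Discs are closed. For $B=B(z,\ell)$, put $2B=B(z,2\ell)$ and $A(B)=\{\ell\le|x-z|\le2\ell\}$. An *$\ell$-ball* is a disc $B(z,\ell)$ with $z\in\ell\mathbb Z^2$. A *crossing* of an annulus is a path in it joining its two boundary circles.

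We use the standard consequences of incompressibility [PS; KLO, Ch. 11]. Lebesgue measure is invariant for (1.1). Under $\mathbb P$, the pair $(V(X_t+\cdot),X_{t+\cdot}-X_t)$ has the same law as $(V,X)$. In particular,

$$\mathbb E(X_t^*)^p\le C_pt^p\qquad(t\ge1).\tag{2.1}$$

We have $\mathbb E(\psi(x)-\psi(y))^2\le C|x-y|^{2\gamma}$. Dudley's bound and the Borell–TIS inequality [AT] give

$$\mathbb P\big(\operatorname{osc}_{B(x,w)}\psi>sw^\gamma\big)+\mathbb P\Big(\sup_{B(x,1)}|V|>s\Big)\le Ce^{-cs^2}.\tag{2.2}$$

The oscillation bound also holds for any centered Gaussian field with smaller increment variances. By a union bound, for each $\varepsilon>0$, with overwhelming probability in $L$,

$$|V(x)|\le L^\varepsilon,\qquad|\psi(x)-\psi(y)|\le L^\varepsilon|x-y|^\gamma\qquad(x,y\in B(0,3L)).\tag{2.3}$$

Put $\Theta^\ell=\ell^\gamma\Theta(\cdot/\ell)$ and $\|F\|^2=\int|k|^{2+2\gamma}|\hat F|^2$. Then $\|\Theta^\ell\|=\|\Theta\|$.

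**Lemma 1 (independent shifts).** *Let $F_j=\Theta_j^{\ell_j}$, $1\le j\le n$, where $\ell_j\ge1$ and the $\Theta_j$ belong to a fixed finite subset of $C_c^\infty(\mathbb R^2\setminus\{0\})$. Suppose that $\|\sum b_jF_j\|^2\le K|b|^2$ for all $b\in\mathbb R^n$. Then, for some $\sigma>0$ depending only on $K,\gamma,a$, we can realize*

$$\psi=\psi'+\sigma\sum_j\xi_jF_j+\varrho,\qquad\sup|\varrho|\le C\sum_j|\xi_j|\ell_j^{-2}.$$

*The $\xi_j$ are independent standard normals. The field $\psi'$ is continuous, centered Gaussian and independent of them. It vanishes at $0$, and its covariance is dominated by that of $\psi$.*

*Proof.* Let $\Pi$ be a smooth even Fourier multiplier, equal to $1$ near $0$ and supported where $a$ is bounded below. For a finitely supported signed measure $\nu$ of total mass zero, Cauchy–Schwarz gives

$$\langle\nu,\Pi F\rangle^2\le C\|F\|^2\operatorname{Var}\langle\nu,\psi\rangle.$$

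Take $F=\sum b_jF_j$ and maximize over $|b|=1$. For small $\sigma$ we get $\sigma^2\sum_j\langle\nu,\Pi F_j\rangle^2\le\operatorname{Var}\langle\nu,\psi\rangle$.

Thus the covariance of $\psi$ minus that of $\sigma\sum\xi_j(\Pi F_j-\Pi F_j(0))$ is a covariance. It defines $\psi'$. Finally,

$$\sup|\Pi\Theta^\ell-\Theta^\ell|\le C\ell^\gamma\int_{|k|\ge c\ell}|\hat\Theta|\le C\ell^{-2}.\qquad\square$$

## 3. Level lines pass through few gates

**Lemma 2 (one level).** *Fix $\varepsilon>0$. Let $\ell\ge r\ge2$, $B=B(z,\ell)$ and $h\in\mathbb R$. With overwhelming probability in $r$, there are at most $r^\varepsilon$ $(\ell/r)$-balls whose union meets every crossing of $A(B)$ on which $|\psi-\psi(z)-h|\le2\ell^\gamma/r$.*

*Proof.* Translate so that $z=0$, and assume that $r$ is large. Fix $q$, and integers $m\ge4/(\varepsilon\gamma)$ and $n\ge2q/\varepsilon$. Put

$$\rho=\lceil r^{\varepsilon/2}\rceil,\qquad H=\ell^\gamma\rho^{-\gamma/2},\qquad\delta=3\ell^\gamma/r.$$

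**Setup.** Choose $n$ disjoint open intervals in $(1,2)$. In each, choose radii $u_0<\dots<u_m$. Choose also smooth radial functions $\Theta_0,\dots,\Theta_m\ge0$, supported at radii in that interval, such that:

- $\Theta_0=1$ on $\{u_0\le|x|\le u_m\}$;
- for $j\ge1$, $\Theta_j=0$ on $\{|x|\le u_{j-1}\}$ and $\Theta_j=1$ on $\{|x|=u_j\}$.

Apply Lemma 1 to all these functions at scale $\ell$, and put $\chi=\psi-\varrho$. With overwhelming probability, $|\varrho|\le\ell^\gamma/r$. It therefore suffices to block the crossings on which $|\chi-h|\le\delta$.

Cut each circle $\{|x|=u_j\ell\}$, $j\ge1$, into $\rho$ equal closed arcs. By (2.2), with overwhelming probability $\psi'$ oscillates by at most $H$ on each arc. Condition on such a $\psi'$. The shifts are radial, so $\chi$ has the same property for every $\xi$.

Work with one of the $n$ intervals, and put $A_j=\{u_0\ell\le|x|\le u_j\ell\}$. Cut the inner circle into $\lceil60r\rceil$ equal closed arcs, called *terminals*. Each lies in an $(\ell/r)$-ball. A terminal is *live* if some crossing of $A_m$ with $|\chi-h|\le\delta$ starts on it. Every crossing that we must block meets a live terminal.

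For a terminal $b$ and $1\le j\le m$, define

$$M_j(b)=\inf_P\max_P\chi,\qquad M_j'(b)=\inf_P\max_P\big(\chi+H\Theta_j(\cdot/\ell)\big),$$

where $P$ ranges over the crossings of $A_j$ starting on $b$.

**For each $j$, at most $5\rho$ live terminals have $M_j'(b)<h-\delta$.** For each such terminal, take a path witnessing that it is live, and stop it when it first reaches the outer circle of $A_j$. Suppose that six of these paths end in the same arc $\alpha$. Three of the six terminals are pairwise disjoint.

Let $K$ be the union of $\alpha$ and the three corresponding paths. On $K$ we have $\chi+H\Theta_j(\cdot/\ell)\ge h-\delta$.

Each of the three terminals also starts a crossing on which this function is less than $h-\delta$. Let $K'$ be the union of those crossings and the complement of $\alpha$ in the outer circle.

The sets $K,K'\subset A_j$ are disjoint and path connected. Both meet each of three disjoint arcs of the inner circle. So four points of that circle belong alternately to $K$ and $K'$. This contradicts the Jordan curve theorem.

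**The remaining live terminals.** These satisfy $M_j(b)\le h+\delta$ and $M_j'(b)\ge h-\delta$ for every $j$. We bound the probability of this event for a fixed $b$.

Each of $M_j,M_j'$ equals $\sigma\ell^\gamma\xi_0$ plus a variable independent of $\xi_0$. The probability that any of them lies in $[h-\delta,h+\delta]$ is therefore at most $C/r$. If none does, then $M_j<h<M_j'$ for all $j$.

The variable $M_j$ depends only on $\xi_0,\dots,\xi_j$ and is nondecreasing in $\xi_j$. Increasing $\xi_j$ by $H/(\sigma\ell^\gamma)$ turns it into $M_j'$. Given the earlier variables, the condition $M_j<h<M_j'$ thus confines $\xi_j$ to an interval of that length. All $m$ conditions hold with probability at most $C(H/\ell^\gamma)^m\le C/r$.

**Conclusion.** The expected number of live terminals is at most $5m\rho+C$. This number exceeds $r^\varepsilon$ with conditional probability at most $Cr^{-\varepsilon/2}$. The $n$ intervals give conditionally independent trials, and one success suffices. All of them fail with probability at most $Cr^{-q}$. $\square$

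**Lemma 3 (gates).** *Fix $\varepsilon>0$. Let $\ell\ge R\ge2$, and let $B$ be an $\ell$-ball. With overwhelming probability in $R$, there are at most $R^{\gamma+\varepsilon}$ $(\ell/R)$-balls, each meeting $2B$, whose union meets every crossing of $A(B)$ on which $\operatorname{osc}\psi\le\ell^\gamma/R^2$.*

We call these balls the *gates* of $B$.

*Proof.* Fix an integer $k>4/\varepsilon$. Put $r=R^{1/k}$, $\ell_j=\ell r^{-j}$ and $\delta_j=\ell_j^\gamma/r$. With overwhelming probability, $\psi$ oscillates by at most $r\ell^\gamma$ on the disc of radius $10\ell$ concentric with $B$.

For each $j<k$, apply Lemma 2 with exponent $\varepsilon/2$ to all $\ell_j$-balls $B'$ meeting $2B$ and all $h\in\delta_j\mathbb Z$ with $|h|\le2r\ell^\gamma$. The number of applications is polynomial in $R$. Rounding the level gives the following, for every such $B'$ and every real $h$. The crossings of $A(B')$ with $|\psi-h|\le\delta_j$ are blocked by at most $r^{\varepsilon/2}$ $\ell_{j+1}$-balls.

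Call a crossing as in the statement *flat*. For large $R$, its oscillation is at most $\delta_k/2$. We construct sets $\mathcal P_j$ of pairs $(B',h)$, where $B'$ is an $\ell_j$-ball meeting $2B$ and $h\in\delta_j\mathbb Z$. They will have this property: for each flat crossing there is a pair in $\mathcal P_j$ such that the crossing meets $B'$ and satisfies $|\psi-h|\le\delta_j$ throughout.

For $j=0$, use $B'=B$ and at most $Cr^2$ levels. A flat crossing associated with $(B',h)\in\mathcal P_j$ contains a crossing of $A(B')$. It therefore meets one of $r^{\varepsilon/2}$ smaller balls. Its next level can be chosen among the at most $Cr^\gamma$ points of $\delta_{j+1}\mathbb Z$ within $2\delta_j$ of $h$. This defines $\mathcal P_{j+1}$.

For large $R$ we obtain $|\mathcal P_k|\le Cr^{2+k(\gamma+\varepsilon/2)}\le R^{\gamma+\varepsilon}$. $\square$

## 4. Capacity and current

This section is deterministic. Let $\psi$ be smooth and $\kappa\in(0,1]$. Put

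$$\mathcal L=\kappa\Delta+V\cdot\nabla,\qquad\mathcal L^*=\kappa\Delta-V\cdot\nabla,\qquad\mathcal E_U(g)=\kappa\int_U|\nabla g|^2.$$

For a one-form $\alpha$, define $\omega(\alpha)=\kappa\star\alpha+\psi\alpha$ and $\omega^*(\alpha)=\kappa\star\alpha-\psi\alpha$, where $\star$ is the Hodge star. Then

$$d\omega(dg)=\mathcal Lg\,dx,\qquad d\omega^*(dg)=\mathcal L^*g\,dx,$$

$$\alpha\wedge\omega(\alpha')=\alpha'\wedge\omega^*(\alpha)=\kappa\,\alpha\cdot\alpha'\,dx+\psi\,\alpha\wedge\alpha'.\tag{4.1}$$

### 4.1 Capacity

Let $A$ be a closed round annulus. Let $f,f^*$ solve $\mathcal Lf=0$ and $\mathcal L^*f^*=0$, with value $0$ on the inner circle and $1$ on the outer circle. Define $\operatorname{Cap}(A)=\mathcal E_A(f)$. For a disc $B$, write $\operatorname{Cap}(B)=\operatorname{Cap}(A(B))$.

Let $\oint$ denote the counterclockwise period of a closed form. By Stokes' theorem and (4.1),

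$$\operatorname{Cap}(A)=\oint\omega(df)=\int_Adf^*\wedge\omega(df)=\oint\omega^*(df^*).\tag{4.2}$$

If $\chi$ is smooth, equal to $0$ near the inner circle and $1$ near the outer circle, then

$$\operatorname{Cap}(A)=\int_Ad\chi\wedge\omega^*(df^*)=-\int_Af^*\mathcal L\chi\le\int_A|\mathcal L\chi|.\tag{4.3}$$

Fix a smooth $\Phi:\mathbb R\to[0,1]$, equal to $1$ below $1/3$ and $0$ above $2/3$. For $A=A(B)$, the function $q_B=\Phi(f)$ extends smoothly by $1$ on $B$ and by $0$ outside $2B$. Since $\mathcal Lq_B=\kappa\Phi''(f)|\nabla f|^2$,

$$\int\big(|\mathcal Lq_B|+\kappa|\nabla q_B|^2\big)\le C\operatorname{Cap}(B).\tag{4.4}$$

Suppose that discs $B_j$ cover the middle circle of an annulus $A$, and that the discs $2B_j$ lie in its interior with bounded overlap. Apply (4.3) with $\chi=1-\Phi(\sum q_{B_j})$ inside the middle circle and $\chi=1$ outside it. By (4.4),

$$\operatorname{Cap}(A)\le C\sum_j\operatorname{Cap}(B_j).\tag{4.5}$$

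The next lemma bounds the failure of detailed balance by $\sup|\psi|$, however large the capacity is.

**Lemma 4.** *There is a smooth function $\Psi$ on $A$ such that*

$$d\Psi=\omega(df)-\omega^*(df^*),\qquad\sup_{\partial A}|\Psi|\le4\sup_A|\psi|,\qquad\int_{\partial A}|d\Psi|\le4\operatorname{Cap}(A).$$

*Proof.* The form is closed, and its period is zero by (4.2). On each boundary circle, both $\omega(df)$ and $\omega^*(df^*)$ restrict to positive measures of mass $\operatorname{Cap}(A)$. This proves the existence of $\Psi$ and the last bound.

By (4.1), for every one-form $\theta$,

$$(df+df^*)\wedge\omega(\theta)=2\kappa\,df\cdot\theta\,dx+d\Psi\wedge\theta.\tag{4.6}$$

Choose a smooth positive probability density on each boundary circle. There is a smooth closed form $\theta$ with these restrictions and with $\omega(\theta)$ closed. To construct it, add to the normalized angle form the differential of the solution of a Dirichlet problem.

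We claim that $df\wedge\theta>0$. For $s\in\mathbb R$, the form $\theta+s\,df$ is locally $du$ with $\mathcal Lu=0$. The function $w=\partial_1u-i\partial_2u$ satisfies $|\bar\partial w|\le K|w|$ for some finite $K$. By the similarity principle [V], $w$ is locally a holomorphic function times a continuous nonvanishing factor. Its zeros are thus isolated and have positive index.

The tangential component of $\theta+s\,df$ is positive on both circles. So $w$ has the same winding number on both, and it has no zeros. The same argument applies to $df$, whose radial component is positive on both circles by Hopf's lemma. Hence $df$ and $\theta$ are linearly independent everywhere. Since $\int_Adf\wedge\theta=1$, the claim follows.

As $\omega(\theta)$ is closed, $\int_Adf^*\wedge\omega(\theta)=\int_Adf\wedge\omega(\theta)$. Integrating (4.6) gives

$$\int_{\rm outer}\Psi\theta-\int_{\rm inner}\Psi\theta=2\int_A\psi\,df\wedge\theta.$$

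The right side has absolute value at most $2\sup_A|\psi|$. Let the two densities concentrate at points. Then $|\Psi(x)-\Psi(y)|\le2\sup_A|\psi|$ whenever $x,y$ lie on different boundary circles. Normalize $\Psi$ to vanish at one boundary point. $\square$

### 4.2 Splitting the current

Let $g$ be a nonconstant solution of $\mathcal Lg=0$ near a round annulus $A$, with $0\le g\le1$. Put

$$J=\oint\omega(dg),\qquad E=\mathcal E_A(g).$$

Fix $\eta>0$ and a finite family of discs $B$ whose doubles lie in the interior of $A$.

By Sard's theorem, for almost every $t_0$ the set $Z=A\cap g^{-1}(t_0+\eta\mathbb Z)$ consists of finitely many disjoint smooth curves. They are transverse to $\partial A$ and to all the circles $\partial B,\partial(2B)$. Averaging over $t_0\in[0,\eta]$ with the coarea formula, we can also arrange that

$$F:=\int_Z|\omega(dg)|=\int_Z\kappa|\nabla g|\,ds\le2E/\eta.$$

By the maximum principle, $Z$ contains no contractible loop. An arc with both ends on the same boundary circle cuts off a topological disc, which we call a *cap*. Let $n$ be the number of arcs of $Z$ that cross $A$.

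**The case $n=0$.** We claim that

$$|J|\le2E/\eta+\eta\operatorname{Cap}(A).\tag{4.7}$$

If $Z$ contains a loop, integrating along it gives $|J|\le F$. Otherwise, let $\varphi$ be the continuous function equal to $g$ outside the caps and constant on each maximal cap. Then $\operatorname{osc}\varphi\le\eta$. Stokes' theorem outside the caps shows that $\int_Adf^*\wedge\omega(d\varphi)$ is within $F$ of $J$. By (4.1), this integral equals $\int_{\partial A}\varphi\,\omega^*(df^*)$, which has absolute value at most $\eta\operatorname{Cap}(A)$.

**The case $n\ge1$.** Now $Z$ has no loops. Lift the crossing arcs to the universal cover of $A$, and list them counterclockwise as $\Gamma_i$, $i\in\mathbb Z$.

Let $Q_i$ be the quadrilateral between $\Gamma_{i-1}$ and $\Gamma_i$. Its other two edges are its inner and outer *ends*. Let $U_i$ be $Q_i$ with the caps removed. The interior of $U_i$ is connected and misses $Z$, so $\operatorname{osc}_{U_i}g\le\eta$.

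Choose points $x_i\in\Gamma_i$ periodically, and define

$$d_i=g(x_i)-g(x_{i-1}),\qquad J_i=\int_{x_{i-1}}^{x_i}\omega(dg),$$

$$F_i=\int_{Z\cap\partial U_i}|\omega(dg)|,\qquad e_i=2F_i+\mathcal E_{U_i}(g)/\eta.$$

These sequences are $n$-periodic, so we index them by $\mathbb Z/n$. We have

$$d_i\in\{0,\pm\eta\},\qquad\sum_iJ_i=J,\qquad\sum_ie_i\le9E/\eta,\qquad\Big|\sum_{i\in I}d_i\Big|\le1\tag{4.8}$$

for every cyclic interval $I$.

Fix a lift of a disc $B$ in our family. Each $\Gamma_i$ separates the cover, so the indices of the arcs meeting this lift form an interval. Let $I(B)\subset\mathbb Z/n$ consist of the residues of those $i$ for which both $\Gamma_{i-1}$ and $\Gamma_i$ meet the lift. It is a cyclic interval, possibly empty or full. Identifying arcs with their projections,

$$\text{at most one residue }i\notin I(B)\text{ has }\Gamma_i\cap B\ne\emptyset.\tag{4.9}$$

When $d_i\ne0$, the next lemma compares the single number $J_i/d_i$ with the value of $\psi$ wherever $\Gamma_{i-1}$ and $\Gamma_i$ are close.

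**Lemma 5.** *Let $B$ be a disc in the family, with center $z$, and put $m(B)=\sup_{2B}|\psi-\psi(z)|$. There are numbers $c_i(B)\ge0$ with $\sum_ic_i(B)\le5\operatorname{Cap}(B)$ such that*

$$|J_i-\psi(z)d_i|\le4m(B)|d_i|+e_i+\eta c_i(B)\qquad(i\in I(B)).\tag{4.10}$$

*There are also numbers $c_i(A)\ge0$ with $\sum_ic_i(A)\le5\operatorname{Cap}(A)$ such that*

$$|J_i|\le4\sup_A|\psi|+e_i+\eta c_i(A)\qquad(i\in\mathbb Z/n).\tag{4.11}$$

*Proof.* **Step 1: measuring $J_i$.** Let $\varphi_i$ be the Lipschitz function on $Q_i$ equal to $g$ on $U_i$ and constant on each maximal cap. Let $\chi:Q_i\to[0,1]$ be Lipschitz, equal to $0$ on the inner end and $1$ on the outer end. Then

$$\Big|\int_{Q_i}d\chi\wedge\omega(d\varphi_i)-J_i\Big|\le2F_i.\tag{4.12}$$

Indeed, the integral equals $\int_{\partial U_i}\chi\,\omega(dg)$. Both this quantity and $J_i$ are within $F_i$ of the integral of $\omega(dg)$ over the part of $\partial U_i$ lying on the outer end.

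**Step 2: disjoint quadrilaterals in $A(B)$.** Work in the lift of $A(B)$, and consider the pieces of the arcs $\Gamma_j$ lying in it. The crossing pieces cut it into quadrilaterals $W$. Let $W^\circ$ be $W$ with the caps of the non-crossing pieces removed.

The interior of $W^\circ$ is connected and misses every $\Gamma_j$, so it lies in one $Q_i$. Both sides of $W$ then belong to $\Gamma_{i-1}\cup\Gamma_i$. Thus the indices of adjacent crossing pieces differ by at most one.

If $\Gamma_{i-1}$ and $\Gamma_i$ both meet the lift of $B$, each contains a crossing piece. Going around the annulus, we find a quadrilateral $W_i$ with one side in each of them. It satisfies $W_i^\circ\subset Q_i$. Different indices give quadrilaterals with disjoint interiors. Choose one for each residue in $I(B)$.

Let $f,f^*$ be the potentials of $A(B)$. Each component of $Q_i\setminus W_i^\circ$ is attached to $W_i^\circ$ along one arc of $\partial A(B)$, because $Q_i$ is simply connected. So $f$ extends from $W_i^\circ$ to $Q_i$ by the constant $0$ or $1$ on each component.

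A path in $W_i^\circ$ joining the two sides of $W_i$ separates the two ends of $Q_i$. It also separates the attaching arcs on the inner circle of $A(B)$ from those on the outer circle. Hence the extension is $0$ on one end of $Q_i$ and $1$ on the other. The extension of $f^*$ has the same end values. Thus (4.12) applies to both extensions, with a common sign.

**Step 3: the estimate.** Replace $\psi$ by $\psi-\psi(z)$. This leaves $\mathcal L$ and $F_i$ unchanged, and replaces $J_i$ by $J_i-\psi(z)d_i$. Let $\Psi$ be given by Lemma 4 on $A(B)$.

Extend $\varphi_i$ from $W_i^\circ$ to a function $\varphi$ on $W_i$ that is constant on the maximal caps. Its oscillation is at most $\eta$. It is constant on each side of $W_i$, and these two constants differ by $|d_i|$. Step 2 and (4.6) give

$$|J_i-\psi(z)d_i|\le2F_i+\kappa\Big|\int_{W_i}\nabla f\cdot\nabla\varphi\Big|+\frac12\Big|\int_{W_i}d\Psi\wedge d\varphi\Big|.$$

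The middle term is at most $\eta\mathcal E_{W_i}(f)+\mathcal E_{U_i}(g)/\eta$.

The last integral equals $\int_{\partial W_i}\Psi\,d\varphi$, to which only the two circular ends contribute. Integrating by parts along each end bounds its absolute value by

$$8m(B)|d_i|+\eta\int_{W_i\cap\partial A(B)}|d\Psi|.$$

So (4.10) holds with

$$c_i(B)=\mathcal E_{W_i}(f)+\int_{W_i\cap\partial A(B)}|d\Psi|.$$

Put $c_i(B)=0$ for $i\notin I(B)$. Lemma 4 and the disjointness of the $W_i$ give the bound on $\sum c_i(B)$.

For (4.11), repeat Step 3 with the potentials of $A$ and with $W_i=Q_i$, without shifting $\psi$. Then use $|d_i|\le1$. $\square$

## 5. The capacity bound

**Proposition 6.** *For every $\varepsilon>0$, with overwhelming probability in $L$,*

$$\operatorname{Cap}(B(0,L))\le L^{\gamma+\varepsilon}.$$

*Also, $\mathbb E\operatorname{Cap}(B(0,L))\le C_\varepsilon L^{\gamma+\varepsilon}$ for $L\ge1/8$. Both bounds are uniform in $\kappa\in(0,1]$.*

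*Proof.* Call $\beta$ *admissible* if the first assertion holds with $\beta$ in place of $\gamma$. A radial cutoff in (4.3) gives

$$\operatorname{Cap}(B(0,L))\le C\Big(1+L\sup_{B(0,2L)}|V|\Big).\tag{5.1}$$

Thus $1$ is admissible. By (5.1) and Cauchy–Schwarz, the first assertion also implies the second.

Let $\beta\in(\gamma,1]$ be admissible, and put $s=(\beta-\gamma)/2$. We prove that $\beta-\gamma s$ is admissible. Iteration then gives admissible exponents decreasing to $\gamma$, which proves the proposition.

**Step 1: scales and the good event.** Fix a small $\varepsilon>0$, and put

$$S=L^s,\qquad\ell=L/S,\qquad R=L^\varepsilon,\qquad\ell_j=\ell R^{-j},\qquad w_j=\ell_jR^{-4/\gamma}.$$

Let $k$ be the first index with $w_k<R$. Then $1\le k\le1/\varepsilon$ and $1\le\ell_k<R^{1+4/\gamma}$.

By Lemma 3, admissibility of $\beta$, stationarity and a union bound, the following hold with overwhelming probability in $L$:

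- the bounds (2.3);
- for $j<k$, every $\ell_j$-ball in $B(0,3L)$ has a family of at most $R^{\gamma+\varepsilon}$ gates;
- for $j<k$, every $\ell_j$-ball and every $w_j$-ball in $B(0,3L)$ has capacity at most $R\ell_j^\beta$.

The rest of the proof is deterministic on this event. We take $L$ large. **In an expression $R^C$, the exponent $C$ depends only on $\gamma$.**

Let $g$ be the potential of $A(B(0,L))$, and let $J$ be the capacity to be estimated. By pigeonhole, there is a concentric annulus $A$ of width $20\ell$ in its interior with

$$E=\mathcal E_A(g)\le CJ/S.\tag{5.2}$$

Let $\mathcal B_0$ consist of the $\ell$-balls meeting the middle circle of $A$. Then $|\mathcal B_0|\le CS$. For $j<k$, let $\mathcal B_{j+1}$ consist of the gates of the balls in $\mathcal B_j$. The *fine balls* of $B\in\mathcal B_j$ are the $w_j$-balls meeting $2B$; there are at most $R^C$ of them.

The doubles of all these balls lie within $8\ell$ of the middle circle. Apply §4.2 to this family, with $\eta>0$ to be chosen. We will prove that

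$$J\le R^C\big(SL^\gamma+E/\eta+\eta S\ell^\beta\big).\tag{5.3}$$

By (4.5), $\operatorname{Cap}(A)\le CRS\ell^\beta$. If $n=0$, then (5.3) follows from (4.7). Assume from now on that $n\ge1$.

For a ball $B$ with center $z$ and a cyclic interval $I\subset I(B)$, put

$$Y(B,I)=\Big|\sum_{i\in I}(J_i-\psi(z)d_i)\Big|,\qquad e(I)=\sum_{i\in I}e_i.$$

We use an elementary fact. The part of a cyclic interval covered by $N$ other cyclic intervals is a disjoint union of at most $3N$ intervals, each contained in one of the $N$. To see this, cut at their endpoints.

**Step 2: the top scale.** Every $\Gamma_i$ meets a ball of $\mathcal B_0$. By (4.9), all but at most $CS$ residues are covered by the intervals $I(B)$, $B\in\mathcal B_0$. Use (4.11) on the uncovered residues. On each covered interval, (4.8) and (2.3) give $|\psi(z)\sum d_i|\le CRL^\gamma$. Hence

$$J\le\sum_{(B,I)}Y(B,I)+R^C\big(SL^\gamma+E/\eta+\eta S\ell^\beta\big).\tag{5.4}$$

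The sum has at most $CS$ terms, with $B\in\mathcal B_0$ and pairwise disjoint intervals $I$.

**Step 3: passing to the gates.** Let $j<k$, $B\in\mathcal B_j$ and $I\subset I(B)$. We claim that

$$Y(B,I)\le\sum_{(B',I')}Y(B',I')+R^C\big(\ell_j^\gamma+e(I)+\eta\ell_j^\beta\big).\tag{5.5}$$

Here the sum has at most $3R^{\gamma+\varepsilon}$ terms, each $B'$ is a gate of $B$, and the intervals $I'\subset I\cap I(B')$ are disjoint.

Put $\delta=\ell_j^\gamma/R^2$. Call $i\in I$ *bad* if either of the following holds:

- (a) $\Gamma_i$ meets a gate or fine ball $B'$ of $B$ with $i\notin I(B')$;
- (b) $e_i+\eta\sum_{B'\text{ fine}}c_i(B')>\eta\delta/4$.

By (4.9), at most $R^C$ indices satisfy (a). By Lemma 5, at most $4(e(I)+\eta R^C\ell_j^\beta)/(\eta\delta)$ indices satisfy (b). Since $|d_i|\le\min(1,\eta)$ and $m(B)\le2R\ell_j^\gamma$,

$$m(B)\sum_{i\text{ bad}}|d_i|\le R^C\big(\ell_j^\gamma+e(I)+\eta\ell_j^\beta\big).\tag{5.6}$$

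Suppose that $i\in I$ is not bad and that $d_i\ne0$. Every $x\in\Gamma_i\cap2B$ lies in a fine ball $B'$, and $i\in I(B')$. Also $m(B')\le2R^{-3}\ell_j^\gamma$. Dividing (4.10) for $B'$ by $|d_i|=\eta$ gives

$$|\psi(x)-J_i/d_i|\le5m(B')+\delta/4\le\delta/2.$$

The number $J_i/d_i$ does not depend on $x$. Therefore $\Gamma_i$ contains a crossing of $A(B)$ on which $\operatorname{osc}\psi\le\delta$. This crossing meets a gate $B''$. Since $i$ is not bad, $i\in I(B'')$.

So every $i\in I$ not covered by the intervals of the gates is bad or has $d_i=0$. By (4.10) for $B$ and (5.6), these indices contribute only to the error term in (5.5).

Split the covered indices into intervals $I'$ as above. On each of them, replace the value of $\psi$ at the center of $B$ by its value at the center of the gate. By (4.8) and (2.3), each replacement costs at most $3R\ell_j^\gamma$. This proves (5.5).

**Step 4: the bottom scale.** For $B\in\mathcal B_k$ and $I\subset I(B)$, we claim that

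$$Y(B,I)\le R^C+2e(I).\tag{5.7}$$

The interior gradient estimate on discs of radius $\kappa/R$ gives $\kappa|\nabla g|\le CR$ on $B$. For $x,y\in B$, integration by parts along the segment $[x,y]$ then gives

$$\Big|\int_{[x,y]}\big(\kappa\star dg+(\psi-\psi(z))\,dg\big)\Big|\le CR\ell_k\le R^C.$$

The interval $I$ is represented by at most two integer intervals $(i_0,i_1]$ for which $\Gamma_{i_0}$ and $\Gamma_{i_1}$ meet the same lift of $B$. Choose $x$ and $y$ in these two intersections. The sum of $J_i-\psi(z)d_i$ over $(i_0,i_1]$ differs from the displayed integral by at most $F_{i_0+1}+F_{i_1}\le e(I)$. This proves (5.7).

**Step 5: summation.** Start from (5.4), apply (5.5) for $k$ generations, and finish with (5.7). The intervals in each generation are disjoint, so their values $e(I)$ sum to at most $9E/\eta$.

Since $k\le1/\varepsilon$, the number $n_j$ of pairs in generation $j$ satisfies

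$$n_j\le CS(3R^{\gamma+\varepsilon})^j\le SR^{2+j\gamma}.$$

Thus $n_j\ell_j^\gamma\le R^2S\ell^\gamma$, and in particular $n_k\le R^2S\ell^\gamma$. Because $\beta\ge\gamma$, we also have $n_j\ell_j^\beta\le R^2S\ell^\beta$. Summing the errors proves (5.3).

Choose $\eta=(E/(S\ell^\beta))^{1/2}$. By (5.2) and (5.3),

$$J\le R^C\big(SL^\gamma+\sqrt{J\ell^\beta}\big).$$

Consequently,

$$J\le R^C\big(L^{\gamma+s}+L^{\beta(1-s)}\big)\le2L^{\beta-\gamma s+C\varepsilon}.$$

Here $C$ does not depend on $\varepsilon$, so $\beta-\gamma s$ is admissible. $\square$

## 6. The upper bounds in Theorem A

We prove that

$$\lambda(L)\le C_\varepsilon L^{\gamma-2+\varepsilon}\qquad(L\ge1).\tag{6.1}$$

First let $\kappa>0$. Write $q_z=q_{B(z,L/4)}$. Let $D_z$ count the completed downcrossings of $q_z(X_s)$ from $1$ to $0$ during $[0,t]$. An interval $[s,s']$ with $|X_{s'}-X_s|\ge L$ contains a downcrossing for every $z\in B(X_s,L/4)$. Therefore

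$$N_L(t)\le CL^{-2}\int D_z\,dz.$$

Let $H_s$ be the predictable indicator that a downcrossing of $q_0(X)$ is in progress. Since $q_0\le1$, we have $D_0\le-\int_0^tH_s\,dq_0(X_s)$. For the process started at $x$, Itô's formula gives

$$E_x^\psi D_0\le\int_0^tE_x^\psi|\mathcal Lq_0|(X_s)\,ds.$$

Use stationarity of $V$, invariance of Lebesgue measure, and (4.4):

$$\int\mathbb ED_z\,dz=\mathbb E\int E_x^\psi D_0\,dx\le Ct\,\mathbb E\operatorname{Cap}(B(0,L/4)).$$

Proposition 6 now gives (6.1), uniformly in $\kappa\in(0,1]$.

As $\kappa\downarrow0$, the paths converge almost surely, uniformly on $[0,t]$, to the path with $\kappa=0$. The count $N_L(t)$ of the limit is at most the lower limit of the counts $N_{L/2}(t)$. Fatou's lemma gives (6.1) for $\kappa=0$.

Part 1 of Theorem A follows from

$$\mathbb P(X_t^*\ge L)\le\mathbb EN_L(t)\le t\lambda(L).\tag{6.2}$$

Part 2 follows by Borel–Cantelli along dyadic times.

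Finally, integrate the tail bound over $1\le L\le t^2$, and use (2.1) with large $p$ for $L>t^2$. This gives $\mathbb E(X_t^*)^{2-\gamma}\le C_\varepsilon t^{1+2\varepsilon}$ for $t\ge1$. Hence $\zeta(2-\gamma)\le1$.

## 7. The lower bounds

### 7.1 Proof of Theorem C

Let $\rho_L$ be the Gaussian kernel of width $L$. Define the stationary fields

$$V_L=\rho_L*V,\qquad G=\rho_L*(V_L/|V_L|),$$

with $0/0=0$. Then $|G|\le1$ and $|\nabla G|\le C/L$. By stationarity, Gaussianity and the spectral assumption,

$$\mathbb E[G(0)\cdot V(0)]=\mathbb E|V_L(0)|\ge cL^{\gamma-1}.$$

Put $v(t)=t^{-1}\mathbb E[G(0)\cdot X_t]$. The environment seen from the particle is stationary, so $\mathbb E[G(X_s)\cdot V(X_s)]$ does not depend on $s$. Therefore, for large $L$,

$$v(1)=\int_0^1\mathbb E[G(0)\cdot V(X_s)]\,ds\ge cL^{\gamma-1}-C/L\ge c'L^{\gamma-1}.$$

The same stationarity gives $\mathbb E[G(X_t)\cdot(X_{2t}-X_t)]=tv(t)$. Hence

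$$v(t)-v(2t)=\frac1{2t}\,\mathbb E\big[(G(X_t)-G(0))\cdot(X_{2t}-X_t)\big].$$

Let $h_L(u)=u\min(1,u/L)$. For $u,u'\ge0$ we have $u'\min(1,u/L)\le h_L(u)+h_L(u')$. So the right side above is at most $Ct^{-1}\mathbb Eh_L(|X_t|)$. Telescoping gives, for every $n$ and all large $L$,

$$cL^{\gamma-1}\le\sum_{j<n}2^{-j}\,\mathbb Eh_L(|X_{2^j}|)+2^{-n}\,\mathbb E|X_{2^n}|.\tag{7.1}$$

Suppose that the series in Theorem C converges. Then the last term of (7.1) tends to $0$ as $n\to\infty$, and

$$c\le\sum_{j\ge0}2^{-j}\,\mathbb E\big[L^{1-\gamma}h_L(|X_{2^j}|)\big].$$

But $L^{1-\gamma}h_L(u)\le u^{2-\gamma}$, and $L^{1-\gamma}h_L(u)\to0$ for each $u$ as $L\to\infty$. Dominated convergence gives a contradiction.

So the series diverges, and $\zeta(2-\gamma)\ge1$. Jensen's inequality gives the bound for larger $p$. $\square$

### 7.2 Completion of Theorem A

Our planar field satisfies the hypothesis of Theorem C. Together with §6, this gives $\zeta(2-\gamma)=1$.

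It remains to bound $\lambda(L)$ from below. By (6.1) and (6.2), for $t\ge1$,

$$t^{-1}\mathbb Eh_L(|X_t|)\le\frac1L+2\int_1^\infty\lambda(u)\min(1,u/L)\,du,\qquad t^{-1}\mathbb E|X_t|\le C_\varepsilon t^{-\frac{1-\gamma}{2-\gamma}+\varepsilon}.$$

Use (7.1) with $2^n$ comparable to $L^3$. Its last term is $o(L^{\gamma-1})$, so

$$\int_1^\infty\lambda(u)\min(1,u/L)\,du\ge cL^{\gamma-1}/\log L.$$

Fix $\delta\in(0,1)$. By (6.1) with $\varepsilon$ sufficiently small, the range $u\notin[L^{1-\delta},L^{1+\delta}]$ contributes $o(L^{\gamma-1}/\log L)$. Since $\lambda$ is nonincreasing,

$$L^{1+\delta}\lambda(L^{1-\delta})\ge cL^{\gamma-1}/\log L$$

for all large $L$. As $\delta$ is arbitrary, $\lambda(L)\ge L^{\gamma-2-o(1)}$. $\square$

## 8. Trapping and the proof of Theorem B

The flow conserves $\psi$, so only molecular diffusion can change its value along the path.

**Lemma 7.** *For every $\varepsilon>0$, with overwhelming probability in $t$,*

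$$\sup_{s\le t}|\psi(X_s)|\le t^{1/2+\varepsilon}.$$

*Proof.* If $\kappa=0$, then $\psi(X_s)=0$. Let $\kappa>0$. By stationarity, we may start the particle uniformly in the unit disc and estimate $\psi(X_s)-\psi(X_0)$.

Put $D=B(0,t^2)$ and $M=t^{\varepsilon/3}$. By (2.1) and (2.2), with overwhelming probability the particle stays in $D$ until time $t$, and $|V|\le M$ on $D$.

Fix a field with $|V|\le M$ on $D$. Let $u_s$ be the density of the process killed on $\partial D$. For $\mu\in\mathbb R$, the field $e^{2\mu\psi}V$ is divergence free. The drift therefore drops out of the weighted energy identity:

$$\frac d{ds}\int_De^{2\mu\psi}u_s^2=-2\kappa\int_De^{2\mu\psi}\big(|\nabla u_s|^2+2\mu u_s\nabla u_s\cdot\nabla\psi\big)\le2\mu^2M^2\int_De^{2\mu\psi}u_s^2.$$

For $\mu=\pm1/(M\sqrt t)$, the weighted integral is bounded by a constant on $[0,t]$. By Cauchy–Schwarz,

$$\int_{\{|\psi|>t^{1/2+\varepsilon}/2\}}u_s\le Ct^2\exp(-t^{2\varepsilon/3}/2).$$

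Take a union bound over integer times $s\le t$.

With overwhelming probability, $W$ oscillates by at most $M$ between consecutive integer times up to $t$. While the particle stays in $D$, $\psi(X_s)$ then changes by at most $3M^2$ on each such interval. Also $|\psi(X_0)|\le M$. Both errors are $o(t^{1/2+\varepsilon})$. $\square$

**Lemma 8.** *There is $c>0$ with the following property. For $h\ge1$ and $\Lambda\ge2$, with probability at least $1-C\Lambda^{-c}$, we have $\psi>h$ on some circle centered at $0$ of radius at most $\Lambda h^{1/\gamma}$.*

*Proof.* Put $n=\lfloor\log_{16}\Lambda\rfloor$, and $\ell_j=4^jh^{1/\gamma}$ for $n<j\le2n$. Choose a smooth $\Theta$ supported in $\{1/2<|x|<2\}$ and equal to $1$ on the unit circle.

By scaling, the inner products associated with $\|\cdot\|$ satisfy

$$|\langle\Theta^{\ell_i},\Theta^{\ell_j}\rangle|\le C4^{-(2+\gamma)|i-j|}.$$

So Lemma 1 applies with $\sigma$ independent of $n$ and $h$. Its error satisfies $\sup|\varrho|\le1$ except with probability at most $C16^{-n}$.

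Put $Z_j=\ell_j^{-\gamma}\max_{|x|=\ell_j}|\psi'(x)|$. By (2.2), $\mathbb E\sum Z_j\le Cn$. The sum is the supremum of the Gaussian variables $\sum_j\pm\ell_j^{-\gamma}\psi'(x_j)$, over all signs and all $|x_j|=\ell_j$. Their variances are at most

$$C\int\Big(\sum_j\phi(\ell_j|k|)\Big)^2\frac{dk}{|k|^2}\le Cn,\qquad\phi(u)=u^{-\gamma}\min(1,u).$$

Here we used that $\sum_j\phi(\ell_j|k|)$ is uniformly bounded and that $\int_0^\infty\phi(u)\,du/u<\infty$.

By Borell–TIS, there is a constant $K$ such that $\sum Z_j\le Kn$ with probability at least $1-e^{-n}$. In that case, at least $n/2$ indices have $Z_j\le2K$.

The $\xi_j$ are independent of $\psi'$. Except with conditional probability $e^{-cn}$, one of these indices also has $\sigma\xi_j>2K+2$. On the corresponding circle, $\psi>2\ell_j^\gamma-1\ge h$. $\square$

**Proof of Theorem B.** Fix $b>1/(2\gamma)$. Apply Lemma 8 with $h=t^{1/2+\varepsilon}$ and $\Lambda=t^\varepsilon$, where $\varepsilon$ is so small that $\Lambda h^{1/\gamma}\le t^b$. Call the resulting event $\Omega_t$. It depends only on $\psi$, and $\mathbb P(\Omega_t^c)\le Ct^{-c}$.

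On $\Omega_t$, a path with $X_t^*>t^b$ must reach a point where $\psi>h$. By Lemma 7, (2.1) and Cauchy–Schwarz, for every $p\ge0$,

$$\mathbb E\big[(X_t^*)^p\,\mathbf 1_{\Omega_t}\mathbf 1_{\{X_t^*>t^b\}}\big]\le C_p/t.\tag{8.1}$$

Sum over dyadic $t$. Almost surely, for all large dyadic $t$, the event $\Omega_t$ occurs and $E^\psi(X_t^*)^p\le t^{pb}+1$. Now use monotonicity in $t$ and let $b\downarrow1/(2\gamma)$ along a sequence. This proves part 1 for integer $p$, and Jensen's inequality gives all $p>0$.

For part 2, put $p_0=2-\gamma$. The case $p=0$ of (8.1) gives

$$\mathbb P(|X_t|>t^b)\le Ct^{-c}.\tag{8.2}$$

If $\gamma>2/3$, we can choose $b<1/p_0$. If $\kappa=0$, then $\psi(X_t)=0$, and Lemma 8 with $h=1$ gives (8.2) for every $b>0$ and every $\gamma$. In either case, fix $b<1/p_0$ for which (8.2) holds.

For $0<p<p'$, Hölder's inequality gives

$$\mathbb E|X_t|^p\le t^{pb}+\big(\mathbb E|X_t|^{p'}\big)^{p/p'}(Ct^{-c})^{1-p/p'}.$$

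Hence

$$\frac{\zeta(p)}p\le\max\Big\{b,\ \frac{\zeta(p')}{p'}-c\Big(\frac1p-\frac1{p'}\Big)\Big\}.$$

By Theorem A, $\zeta(p_0)/p_0=1/p_0>b$. Taking $p'=p_0$ gives $\zeta(p)<p/p_0$ for $p<p_0$. Taking $p=p_0$ gives $\zeta(p')>p'/p_0$ for $p'>p_0$. $\square$
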